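\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GaL}{\Gamma\mathrm{L}}
\newcommand{\Ree}{{}^2\mathrm{G}_2}
\newcommand{\Syl}{\mathrm{Syl}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\F}{\mathbb F}

\begin{document}
\title[Strongly $p$-embedded subgroups and covers]{Strongly $p$-embedded subgroups and covers of the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $G$ be a finite group and $p$ a prime. A proper subgroup $H$ of $G$ is called \emph{strongly $p$-embedded} when
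\begin{enumerate}
\item $|H|$ is divisible by $p$; and
\item $H\cap H^g$ is a $p'$-group for each $g\in G\setminus H$.
\end{enumerate}
For $p=2$, the groups with such a subgroup were determined by Suzuki \cite{Su} and Bender \cite{Be}. For odd $p$ and $m_p(G)\ge2$, the corresponding list is obtained from the classification of the finite simple groups \cite[7.6.1]{GLS}. It therefore cannot be applied to an unknown simple group during a proof of the classification, and an odd analogue of the Bender--Suzuki theorem is wanted for that purpose.

Ho \cite{Ho} studied groups with trivial intersection Sylow $p$-subgroups and a quadratic module. The work closest to ours is that of Parker and Stroth \cite{PS}. They characterize the unitary and Ree groups under a $\mathcal K$-group hypothesis, assuming that $H$ has even order and that $m_p(C_H(t))\ge2$ for all involutions $t\in H$. (A \emph{$\mathcal K$-group} is one whose simple sections are known simple groups.) Their method rests on the involutions of $H$. It says nothing when $|H|$ is odd, and their hypotheses exclude $\PSL_2(p^r)$.

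Here we use a geometric method which needs no involutions. From now on $p$ is odd. Our first two theorems have no $\mathcal K$-group hypothesis, and only the rank of the Sylow $p$-subgroups is restricted.

\begin{theorem}\label{T1}
Suppose that $m_p(G)\ge3$ and that $H$ is a $p$-soluble strongly $p$-embedded subgroup of $G$ with $O_{p'}(H)=1$. Let $P\in\Syl_p(H)$. Then either
\begin{enumerate}
\item $F^*(G)\cong\PSL_2(p^r)$ for some $r\ge3$; or
\item $P$ is non-abelian, and all elements of order $p$ in $Z(P)$ are conjugate in $H$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
Suppose that $m_p(G)\ge3$ and that $H$ is a strongly $p$-embedded subgroup of $G$ with $O_{p'}(H)=1$. If $|H|$ is odd, then $F^*(G)\cong\PSL_2(p^r)$ with $p^r\equiv3\pmod4$.
\end{theorem}

The third theorem is an odd analogue of Suzuki's theorem on independent Sylow $2$-subgroups. In it, the assumptions of Parker and Stroth on involutions become conclusions.

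\begin{theorem}\label{T3}
Suppose that $G$ is simple and that distinct Sylow $p$-subgroups of $G$ meet trivially. Let $P\in\Syl_p(G)$ and $H=N_G(P)$. Assume that $C_G(P)\le P$ and $m_p(Z(P))\ge3$.
\begin{enumerate}
\item Either $G\cong\PSL_2(p^r)$, or $|H|$ is even and $m_p(C_H(t))\ge2$ for all involutions $t\in H$.
\item If the $2$-local subgroups of $G$ are $\mathcal K$-groups, then $G$ is isomorphic to $\PSL_2(p^r)$, to $\PSU_3(p^r)$ or, with $p=3$, to $\Ree(3^r)$.
\end{enumerate}
\end{theorem}

We can also remove the parity assumption from the main theorem of \cite{PS} for simple groups of $p$-rank at least $3$.

\begin{corollary}\label{C4}
Suppose that $G$ is simple, that its proper subgroups are $\mathcal K$-groups and that $m_p(G)\ge3$. Let $H$ be strongly $p$-embedded with $O_{p'}(H)=1$. If no involution $t\in H$ has $m_p(C_H(t))\le1$, then $G$ is of Lie type of rank $1$ in characteristic $p$.
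\end{corollary}

As in \cite{PS}, the point of these results is that their proofs do not use the classification. They fall short of a complete odd Bender--Suzuki theorem. We do not treat $p$-rank $2$ or $O_{p'}(H)\ne1$, and involutions with $m_p(C_H(t))=1$ are dealt with only in the situation of Theorem~\ref{T3}.

Here is an outline of the proof. Section~\ref{prel} contains the group theory that we need. Some \'etale $G$-cover of the affine line in characteristic $p$ has monodromy group lying in no conjugate of $H$, and we choose one whose largest ramification break at infinity is minimal. In Section~\ref{basic} we show that such a cover is rigid. Every deformation of its monodromy at infinity extends to the cover, so rigidity restricts the $p$-local structure of $G$. Sections~\ref{inertia} and \ref{invol} exploit this. The key fact is Proposition~\ref{dichotomy}: either the wild inertia group is elementary abelian, or tame inertia is transitive on its central elements of order $p$. In Section~\ref{abelian} we identify $\PSL_2(q)$. We show that the number $N$ of minimal covers with given monodromy at infinity satisfies $N^p\le N$. The minimal cover is thus unique, and its symmetries produce an action on a curve of genus zero. The theorems are assembled in Section~\ref{last}.

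Several of the tools are due to others. The analysis of bad reduction by means of tails is that of Raynaud \cite{Ra} and Wewers \cite{We}. The idea of deforming a wild cover at its branch point and forcing the family to degenerate appears in work of Pries \cite{Pr1,Pr2}. Lemma~\ref{radius} is modelled on the convexity of radii of convergence of $p$-adic differential equations (see \cite{Ke}), and Lemma~\ref{vertex} on Kato's refined Swan conductor \cite{Ka}.

Group theoretical notation follows \cite{GLS}, and ramification theory follows \cite{Se}. Divisibility of a rational number by $p$ is meant in $\mathbb Z_{(p)}$.

\section{Preliminaries}\label{prel}

\begin{theorem}[Parker, Stroth]\label{PSthm}
Let $H$ be a strongly $p$-embedded subgroup of even order in the simple group $G$. Suppose that $O_{p'}(H)=1$, that $m_p(C_H(t))\ge2$ for all involutions $t\in H$, and that the $2$-local subgroups of $G$ are $\mathcal K$-groups. If $F^*(H)=O_p(H)$ or $H$ is a $\mathcal K$-group, then $G\cong\PSU_3(p^r)$, or $p=3$ and $G\cong\Ree(3^r)$.
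\end{theorem}

\begin{proof} See \cite[Theorems 1.1 and 1.2]{PS}. \end{proof}

\begin{lemma}\label{singer}
Let $q=p^r$ with $r\ge3$, and let $C$ have index at most $p-1$ in $\F_q^\times\le\GL_r(p)$.
\begin{enumerate}
\item Some prime $\ell$ modulo which $p$ has order $r$ divides $|C|$.
\item If $E$ is $p$-soluble and $C\le E\le\GL_r(p)$, then $E\le\GaL_1(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ be the largest prime divisor of $r$. The part of the cyclotomic value $\Phi_r(p)$ composed of primes as in (i) is at least $\Phi_r(p)/s$, and this exceeds $p-1$. The last inequality is immediate for $r=3,4,6$. Otherwise $m=\deg\Phi_r\ge4$ and $\Phi_r(p)>(p-1)^m\ge(p-1)(m+1)\ge(p-1)s$. Hence (i) holds.

Write $C^*=E\cap\F_q^\times=L\times C_0$ with $L\in\Syl_\ell(C^*)$. Every non-trivial element of $L$ generates the field $\F_q$ and has centralizer $C^*$ in $E$. So $L\in\Syl_\ell(E)$, and we may assume that $O_\ell(E)=1$. By the Fong--Swan theorem \cite[10.1]{Na}, the Brauer character of the natural module is afforded by a faithful complex representation of degree $r$. Let $\chi$ be its character. By \cite{FT1}, the Sylow subgroups of $E$ for primes above $2r+1$ are normal. Also the reduction modulo $\ell$ is faithful, and $r<\ell$. Thus $|L|=\ell\le2r+1$.

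Suppose that $C_0$ lies in a proper subfield $\F_{q_0}$. Then $\ell\ge(q-1)/((p-1)(q_0-1))$. This leaves only $q=81$, $\ell=5$ and $C_0=\F_9^\times$. A subgroup of $E$ of order $13$ would be normal and would fix a non-zero vector, so $E$ is a $\{2,3,5\}$-group. Being $3$-soluble, it is soluble, and $F(E)=O_2(E)$. By the $A\times B$ lemma, $L$ acts non-trivially on $C_{O_2(E)}(C_0)\le\GL_2(9)$. This is impossible, since the $2$-subgroups of $\GL_2(9)$ are generated by three elements.

Therefore $\chi_{C_0}$ is multiplicity free. Let $\psi$ be an irreducible constituent of $\chi\bar\chi$, and write $\psi_{C^*}=\sum_\lambda\psi_\lambda\otimes\lambda$ with $\lambda\in\mathrm{Irr}(C_0)$. Then $\psi_\lambda(1)\le r<\ell$. By Brauer's second and third main theorems, $\psi_\lambda$ vanishes on $L^\#$ for all $\lambda\ne1$ if $\psi$ is in the principal $\ell$-block, and for $\lambda=1$ otherwise. These $\psi_\lambda$ have degree divisible by $\ell$, so they are zero. It follows that the centralizer of $C_0$ in $M_r(\mathbb C)$ is $E$-invariant. Its intersection with $E$ is $C^*$, so $C^*$ is normal in $E$ and (ii) follows.
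\end{proof}

\begin{lemma}\label{cyclicfix}
Let a $p'$-group $E$ act on a $p$-group $P$, and let $t\in E$ be an involution with $C_P(t)$ cyclic. Suppose that $A=\Omega_1(Z(P))$ is irreducible, has rank at least $3$ and is inverted by $t$. Then $P$ has an $E$-invariant abelian normal subgroup $U\ge A$ with $P/U$ cyclic.
\end{lemma}

\begin{proof}
Let $U$ be the largest normal subgroup of $PE$ in $P$ with $C_U(t)=1$. Then $t$ inverts $U$, so $U$ is central in $X=[P,t]U$. As $P=XC_P(t)$, the group $P$ induces a cyclic group on $U$. Using $p$th powers and commutators with a generator, we see that every chief factor of $PE$ in $U$ is the tensor product of $A$ with a linear character. So these factors have rank at least $3$.

Assume that $P/U$ is not cyclic, and put $N/U=\Omega_1(Z(P/U))$. By the choice of $U$, $t$ has a non-zero fixed point on each irreducible summand of $N/U$. Hence $N/U$ is irreducible and $C_N(t)=\langle z\rangle$ has order $p$. As $z\notin A$, we have $[z,X]\ne1$. Let $W$ be a chief factor of $PE$ which is a quotient of $[N,C_P(U)]$. Commutation maps $C_P(U)$ onto a submodule $V$ of $\mathrm{Hom}(N/U,W)$, and the images of the members of $V$ span $W$.

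Let $M$ be the hyperplane of $N/U$ inverted by $t$. The restriction of $V$ to $M$ is isomorphic to $C_V(t)$, so it has dimension at most $1$. Moreover $V$ does not annihilate $zU$, so some member of $[V,t]$ has kernel $M$. If $M\ne1$, then $M$ has a conjugate different from $M$. Then $\dim V\le2$, and $V$ is spanned by two maps of rank $1$. As $W$ has rank at least $3$, we conclude that $|N/U|=p$. The image of the homomorphism $\lambda\colon X\to U$, $w\mapsto[z,w]$, now has rank at least $3$.

As $p$ is odd, $\Omega_1(Z_2(P/U))$ is non-cyclic of exponent $p$. So it contains some $xU\ne1$ with $x$ inverted by $t$. Define $\omega\colon P\to\F_p$ by $[x,w]\in z^{\omega(w)}U$. This homomorphism is non-zero and vanishes on $C_P(t)$, so it is non-zero on $X$. Thus $z\in Z_2(X)$ and $x\in Z_3(X)$. The Hall--Witt identity gives
\[ [x,[u,w]]=\lambda(w)^{\omega(u)}\lambda(u)^{-\omega(w)}\qquad(u,w\in X).\]
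Since $t$ inverts $X/X'$, it centralizes $X'/[X',X]$, which is therefore cyclic. So the left side ranges in a cyclic group. Taking $\omega(u)\ne0$, we find that $\lambda(X\cap\ker\omega)$ is cyclic. Then $\lambda(X)$ has rank at most $2$, a contradiction.
\end{proof}

\section{Basic properties of covers of the affine line}\label{basic}

Let $k$ be the algebraic closure of $\F_p$, and let $K$ denote an algebraically closed field containing $k$. A \emph{cover} is a $G$-torsor $Y$, possibly disconnected, over the affine $x$-line over $K$. Its \emph{monodromy group} is the stabilizer of a component. By Raynaud's theorem \cite{Ra}, the monodromy groups are precisely the subgroups generated by $p$-elements.

A \emph{type} is a torsor over $K((1/x))$ under a finite group, which we also regard as a homomorphism $\rho$ from the Galois group. A cover has a type at infinity. Pull-backs are written $Y(g(x))$ and $\rho(g(x))$. The image of $\rho$ is its \emph{inertia group} $I=QC$, where $Q$ is a normal $p$-subgroup and $C$ is a cyclic $p'$-group. The \emph{slope} $\sigma$ is the largest upper ramification break. If $Q\ne1$, the \emph{top group} $A=I^\sigma$ lies in $\Omega_1(Z(Q))$. Let $z$ be a uniformizer of the extension. The formulas for the different and the Herbrand function give
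\[ (gz-z)\,dx/dz=a_gx^{1-\sigma}+\text{terms of lower degree}\qquad(g\in A^\#)\]
with $a_g\in K^\times$, while for $g\in I\setminus A$ the degree is larger. We call $\rho$, or a cover of type $\rho$, \emph{normalized} if all $a_g$ lie in $k$. The substitution $x\mapsto\lambda x$ multiplies $a_g$ by $\lambda^{-\sigma}$. Any cover can be specialized to one over $k$ with the same monodromy group and ramification filtration.

We say that $K$ is \emph{valued} if it is complete for a non-trivial absolute value. Let $D(a,s)$ be the closed disc with centre $a$ and radius $s\in|K^\times|$. The inertia groups of $Y$ over its Gauss point are $p$-groups. If they are trivial, we call the disc \emph{good}. By purity, $Y$ then has a \emph{reduction} on the disc, which is a cover over the residue field and determines $Y$ on the disc. We need two standard consequences of formal and rigid patching; see \cite[Sections 3 and 4]{Ha} and \cite{Ra}.
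\begin{itemize}
\item[(P1)] Let $Y$ be a cover over $k$ of type $\rho$. A \emph{deformation} of $\rho$ is the geometric generic fibre of a torsor over $k[[\pi]]((1/x))$ which reduces to $\rho$. Every deformation is the type of a cover with reduction $Y$ on the unit disc.
\item[(P2)] Over a valued field, torsors on disjoint discs and an algebraic torsor outside smaller concentric discs can be glued to form a cover, using isomorphisms on the annuli of overlap.
\end{itemize}
A cover defined over a trivially valued subfield is given on $|x|>1$ by its type.

Write $R(a,s)$ for the radius of the largest open disc over which $Y$ splits, centred at a generic point of $D(a,s)$ over an extension of $K$.

\begin{lemma}\label{radius}
Let $Y$ be a non-trivial cover of slope $\sigma$ over a valued field.
\begin{enumerate}
\item $-\log R(a,s)$ is a convex function of $\log s$.
\item $R(a,s)=s^{1-\sigma}\min|a_g|$ for large $s$.
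\item Suppose that $D(a,s_0)$ is good, with non-trivial reduction of slope $\sigma_0$. Then $\sigma_0\le\sigma$. If equality holds and $Y$ is normalized, then $s_0=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let the $y_i$ generate the coordinate ring of $Y$, and let $\partial_n$ be the Hasse derivatives with respect to $x$. The cover splits where the Taylor series of the $y_i$ converge. So $R(a,s)^{-1}=\limsup_n\max_i\|\partial_ny_i\|^{1/n}$, with supremum norms over the preimage of $D(a,s)$. The logarithm of each such norm is convex in $\log s$, which gives (i).

Suppose that $I$ acts on an annulus with coordinate $z$, the quotient being an annulus in the $x$-line. Then $x(z')-x(z)$ is a unit times $\prod_{g\in I}(z'-gz)$. Hence
\begin{equation}\label{rad}
R=|dx/dz|\min_{g\ne1}|gz-z|,
\end{equation}
provided that the minimum is less than $|z|$. Near infinity this gives (ii). Just outside $D(a,s_0)$, with $z$ lifting a uniformizer of the reduction, it gives $R(a,s)=s_0(s/s_0)^{1-\sigma_0}$. Now (iii) follows from (i) and (ii).
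\end{proof}

Formula \eqref{rad} also applies to a wild type $\rho$ over a trivially valued field $K$. Regard $\rho(x+h)$ as a torsor on the disc $|h|<|x|$ over the completed algebraic closure of $K((1/x))$. It splits on $|h|<|x|^{1-\sigma}$. On the \emph{critical disc} $|h|\le|x|^{1-\sigma}$, in the coordinate $u=hx^{\sigma-1}$, its reduction has a component $u=v\prod_{g\in A^\#}(1-v/a_g)$. So the slope and the $a_g$ can be read off from the critical disc.

For the rest of the paper, $H$ is strongly $p$-embedded in $G$. Thus a subgroup with a non-trivial normal $p$-subgroup fixes exactly one point of $G/H$. A cover is \emph{essential} if its monodromy group fixes no point of $G/H$. A \emph{tail} is a good disc with essential reduction.

\begin{lemma}\label{Hstructure}
A non-trivial cover $Y$ over a valued field has finitely many tails, and they are disjoint. Over their complement, $Y$ is induced from an $H$-torsor. In particular, an essential cover has a tail.
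\end{lemma}

\begin{proof}
By semistable reduction there is a finite tree of closed discs such that, away from their Gauss points, $Y$ consists of open discs over open discs and of annuli over annuli. Here the punctured disc at infinity counts as an annulus. The stabilizer of such a disc is a $p$-group, and that of an annulus has a normal Sylow $p$-subgroup. So every tail is a vertex of the tree. Tails are disjoint because $Y$ splits on the residue discs of a good disc.

We construct a section of $Y/H$ off the tails, working upwards through the tree. Over a good disc which is not a tail, a section exists by definition. If a vertex is not good, each inertia group over it fixes a unique point of $G/H$, and this defines a section near its Gauss point. Such an inertia group stabilizes each adjacent disc or annulus of $Y$. The full stabilizer of that disc or annulus therefore fixes the same point, and no other. So the section extends to the adjacent discs and annuli, and it is the only section there. It consequently agrees with the sections already constructed.
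\end{proof}

Consider a class of non-trivial covers of a fixed slope $\sigma$, defined over all $K$ by conditions on the monodromy and inertia groups. We call it \emph{stable} if each member over a valued field has a good disc with reduction of slope $\sigma$.

\begin{proposition}\label{rigid}
A normalized member of a stable class has the form $Y'(x+b)$ with $Y'$ defined over $k$.
\end{proposition}

\begin{proof}
By induction on the transcendence degree of a field of definition, it suffices to take $Y$ over the function field of a smooth projective curve $B$ over an algebraically closed field $k_0$, and to descend a translate of $Y$ to $k_0$. We may replace $B$ by finite covers.

By Lemma~\ref{radius}(iii), at each place $\nu$ of $B$ there is a good disc $D(b_\nu,1)$. We can take $b_\nu=0$ for almost all $\nu$ and, after enlarging $B$, $b_\nu\in k_0(B)$ for all $\nu$. These elements define a class in $H^1(B,\mathcal O)$. Every such class is killed by a finite cover: use Frobenius for its nilpotent part and Artin--Schreier covers for its semisimple part. So, after a translation, the unit disc is good at every place.

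After a further enlargement of $B$, the normalization of $B\times\mathbb A^1$ in $Y$ is unramified in codimension one, and so it is \'etale by purity. As $B$ is proper, $\pi_1(B\times\mathbb A^1)=\pi_1(B)\times\pi_1(\mathbb A^1)$ by \cite[X, 1.7]{SGA}. Hence the geometric generic fibre is defined over $k_0$.
\end{proof}

Essential covers exist, as $O^{p'}(G)$ is a monodromy group. Slopes lie in $|G|^{-1}\mathbb Z$, so there are essential covers of least slope over all $K$. We call these \emph{minimal}.

\begin{lemma}\label{minimal}
The minimal covers form a stable class, and their slope exceeds $1$.
\end{lemma}

\begin{proof}
Stability follows from Lemmas~\ref{radius} and \ref{Hstructure}. For a component with group $L$ and genus $g$, the Riemann--Hurwitz formula gives $2g-2\le|L|\bigl(\sigma(1-|Q|^{-1})-1-|I|^{-1}\bigr)$. If $\sigma\le1$, then $|L:Q|+|L:I|\le2$. So $L=Q$, and the cover is not essential.
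\end{proof}

\section{The inertia group of a minimal cover}\label{inertia}

\begin{hypothesis}\label{hyp1}
$H$ is strongly $p$-embedded in $G$, and $\rho$ is the type of a minimal cover over $k$. It has inertia group $I=QC\le H$, slope $\sigma$ and top group $A$ of order $q=p^r$.
\end{hypothesis}

We assume this throughout the section. Let $Z$ be an elementary abelian $p$-subgroup normalized by $I$ and centralized by $Q$. Multiplying $\rho$ by a $Z$-valued cocycle of class $f$ gives a \emph{twist} $\rho\otimes f$. Call $\gamma\in\mathbb Z_{(p)}$ a \emph{weight} of $Z$ if $ex^\gamma$ is Galois invariant for some non-zero $e\in Z\otimes k$. An \emph{exponent} is a positive weight prime to $p$.

By Artin--Schreier theory, $f$ is represented by a sum of invariant monomials $ex^\gamma$ with $e\in Z\otimes K$. Those of degree $\gamma\le0$ may be dropped, and $ex^\gamma$ is equivalent to $\Fr(e)x^{p\gamma}$. Each class has a unique representative involving only exponents. The same holds over $K[[h]]((1/x))$ if we adjoin $p$-power roots of $h$, which we do without comment. We usually suppress the eigenvectors $e$.

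\begin{lemma}\label{centre}
If $Z\ge A$ is as above, then $Z=A$. The module $A$ is irreducible and has exactly one exponent $\tau$ below $\sigma$. Moreover $\tau=d/(q-1)$ with $1\le d\le p-1$, and $C$ acts on $A$ as the subgroup of index $(d,q-1)$ in $\F_q^\times$.
\end{lemma}

\begin{proof}
Let $f$ involve all the exponents of $Z$ below $\sigma$, counted with multiplicity, with algebraically independent coefficients in $\pi k[[\pi]]$. This twist does not alter the torsor on the critical disc, so $\rho\otimes f$ is normalized of slope $\sigma$. By (P1) and Proposition~\ref{rigid}, $\rho\otimes f\cong\rho'(x+b)$ with $\rho'$ over $k$. Only finitely many twists of $\rho$ are isomorphic to a given one, so the coefficients of $f$ are algebraic over $k(b)$. There is thus at most one coefficient.

Every irreducible summand of $Z$ has an exponent in $(0,1]$, and $\sigma>1$. Hence $Z=A$ is irreducible, with a unique exponent $\tau=d/(q-1)$ below $\sigma$. The weights of $A$ in $(0,1]$ are obtained by rotating the $r$ base $p$ digits of $d$, and they are distinct. Each rotation with non-zero last digit gives an exponent. So $d$ has just one non-zero digit.
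\end{proof}

The positive weights of $A$ are therefore the numbers $p^i\tau+m$ with $0\le i<r$ and $m\ge0$.

Let $\rho_1$ be a type with values in a subgroup which has $A$ as a normal subgroup. Assume that its wild inertia centralizes $A$, and that $A$ has the same weights as before. We say that $\rho_1$ has \emph{translation series} $\psi$ if
\[ \rho_1(x+h)\cong\rho_1\otimes\psi(h)x^\tau\quad\text{over }K[[h]]((1/x)),\]
by an isomorphism which is the identity at $h=0$. Such a series is unique. As $\tau\le1$, translation does not change the class of $x^\tau$, so $\psi$ is additive.

\begin{lemma}\label{series}
\begin{enumerate}
\item Suppose that $\rho_1$ has a translation series with lowest term $ch^{p^j}$, where $j\in\mathbb Z$. Then $\rho_1$ has slope $1+\tau/p^j$, and it is normalized if $c\in k$. The quotient $\rho_1/A$ has slope at most $1$ and is invariant under all translations.
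\item $\rho$ has a translation series $\varphi=\sum_{j\ge n}c_jh^{p^j}$ with $c_j\in k$ and $c_n\ne0$. Thus $\sigma=1+\tau/p^n$.
\item Let $\rho_1$ be a deformation of the type of a minimal cover. If it has a translation series with lowest term $ch^{p^n}$, $c\in k^\times$, then $\rho_1$ is a translate of a type over $k$, and $\rho_1/A$ is defined over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the disc $|h|\le|x|^{-\tau/p^j}$, the class $\psi(h)x^\tau$ is equivalent to $(cx^\tau)^{1/p^j}h$. So this is the critical disc, and up to constants from $k$ the reduction is $y^q-y=c^{1/p^j}u$. This gives the first part of (i). The torsor $(\rho_1/A)(x+h)$ splits on $|h|<1$, so $\rho_1/A$ has slope at most $1$. It is invariant under translation by elements transcendental over $K$, and hence by their differences.

For transcendental $c$ we found that $\rho\otimes cx^\tau\cong\rho'(x+b)$ over a finite extension of $k(b)$. Taylor expansion gives a $k$-embedding of this field, with $b\mapsto b+h$, into power series in a $p$-power root of $h$. Let it send $c$ to $c+\varphi(h)$. Then $\varphi\ne0$, and applying the embedding to the isomorphism gives
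\[\rho\otimes(c+\varphi(h))x^\tau\cong\rho'(x+b+h)\cong\rho(x+h)\otimes cx^\tau.\]
So $\varphi$ is the translation series of $\rho$. By uniqueness its coefficients lie in $k$. Part (iii) follows from (i), (P1) and Proposition~\ref{rigid}.
\end{proof}

\begin{proposition}\label{dichotomy}
Either $Q=A$, or $d=1$ and $C$ is transitive on $A^\#$.
\end{proposition}

\begin{proof}
Assume that $d\ne1$. Then $1+\tau$ is an exponent, so $n\ge0$ by Lemma~\ref{centre}. Twisting by $cx^{1+\tau}$ adds $(1+\tau)ch$ to a translation series.

Suppose that $n=0$, and put $\lambda=1+\pi$. For suitable $c\in\pi k[[\pi]]$, the translation series of $\rho(\lambda x)\otimes cx^{1+\tau}$ has lowest term $c_0h$. By Lemma~\ref{series}(iii), $(\rho/A)(\lambda x)$ is defined over $k$. If $\rho/A$ were wild, its coefficients $a_g$ would contradict this. So $Q=A$.

It remains to exclude $n\ge1$. Consider $g(x)=\sum_{i=0}^n(b_ix)^{p^i}$ near the point $(b_0,\dots,b_n)=(0,\dots,0,1)$. At this point $\rho(g(x))$ is the type of a minimal cover, as Frobenius pull-back changes neither the monodromy group nor the slope. Write
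\[ \varphi(g(h))=\sum_{l\ge n}(t_lh)^{p^l},\qquad t_l=\sum_ic_{l-i}^{1/p^l}b_i,\]
and put $t_l=0$ for $l<n$. Modulo terms of negative degree, $g(x)^\tau=\sum_i(\beta_ix^\tau)^{p^i}$. Here $\beta_i=b_i$ for all $i$ if $\tau=1$. Otherwise $\tau<1-1/p$, so that $\beta_n=b_n^\tau$ and $\beta_i=0$ for $i<n$. Since $g$ is additive, $\rho(g(x))$ has translation series
\[ \sum_{j\ge0}\psi_jh^{p^j},\qquad\psi_j=\sum_i\beta_it_{i+j}^{p^j}.\]
At the base point, $\psi_j=0$ for $j<n$ and $\psi_n\ne0$.

There are $n+1$ coordinates $b_0,\dots,b_{n-1},b_n^{1/(q-1)}$. So some irreducible curve through the base point has $\psi_1,\dots,\psi_n$ constant. We work at its generic point. If $i$ is least with $b_i\ne0$, then $\psi_i\ne0$. So $i=0$ or $i=n$. In the latter case $\psi_n$ is a non-zero multiple of $b_n^{\tau+p^n}$, and all the coordinates are constant. Hence $b_0\ne0$.

The type $\rho_1=\rho(g(x))\otimes(-\psi_0x^{1+\tau}/(1+\tau))$ satisfies Lemma~\ref{series}(iii), so $\rho_1\cong\rho'(x+b)$ with $\rho'$ over $k$. Choose a separating variable on the curve and increase it by $\epsilon$. Let $\Delta$ denote the resulting increments, and let a dot denote derivatives. Applying Taylor expansion to the isomorphism shows that $\rho_1$ changes by a translation, that is, by a twist $\eta(\epsilon)x^\tau$. Thus
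\[ \rho(g(x)+\Delta g(x))\cong\rho(g(x))\otimes\Bigl(\frac{\Delta\psi_0}{1+\tau}x^{1+\tau}+\eta(\epsilon)x^\tau\Bigr).\]
Now substitute $\epsilon=h/x$. Then $\Delta g(x)=\sum_i(x\Delta b_i)^{p^i}$ lies in $hK[[h,1/x]]$, so the left side can be computed from $\varphi$. We obtain an equivalence of Artin--Schreier classes
\[ \sum_{l\ge n}\sum_{i\le n}(x\Delta t_l)^{p^l}(\beta_ix^\tau)^{p^i}\sim\frac{\Delta\psi_0}{1+\tau}x^{1+\tau}+\eta(h/x)x^\tau.\]
We compare the monomials which are equivalent to a multiple of $hx^\tau$. On the left, the monomials are $(h^mx^{1-m})^{p^l}x^{p^i\tau}$ with $m\ge1$, and only $m=1$, $l=i=n$ contributes. On the right, a monomial $h^{p^j}x^{\tau-p^j}$ from $\eta$ would contribute only if $\tau=p^j(1+\tau)$. This is impossible, as $\tau$ and $1+\tau$ are both prime to $p$. Therefore $(1+\tau)\beta_n\dot t_n=\dot\psi_0$. Since $\psi_0=\beta_nt_n$ and $t_n$ is a constant multiple of $b_0$, this says that
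\[ \dot b_0/b_0=\dot b_n/b_n.\]
Call this common value $\kappa$.

If $\tau<1$, then $\psi_n=b_n^\tau t_{2n}^{p^n}$ is constant, so $\kappa=0$. Also $t_{n+j}=0$ for $0<j<n$, which makes each such $b_j$ a constant multiple of $b_0$. So every $\dot b_i$ is zero.

If $\tau=1$, put $v_i=\dot b_i-\kappa b_i$, so that $v_0=v_n=0$. Differentiating $\psi_j$ gives $\sum_iv_it_{i+j}^{p^j}=-\kappa\psi_j$ for $1\le j\le n$. The equations with $j<n$ give $v_{n-1}=\dots=v_1=0$ in turn, and the last gives $\kappa=0$. Again every $\dot b_i$ is zero.

In both cases the derivation vanishes on the function field of the curve, which is absurd.
\end{proof}

We also need twists with values in groups of class two. Let $C$ act on a $p$-group $N$ with $A\le Z(N)$ and $N/A$ elementary abelian. As $p$ is odd, $N$ is a Lie ring with group law $u+v+\frac12[u,v]$, and we may extend scalars to Witt vectors. Let $\langle\cdot\rangle$ denote the Teichm\"uller lift, and consider
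\[ \xi=\sum_ie_i\langle y_ix^{\gamma_i}\rangle,\]
where $e_i\in N\otimes W(k)$ has weight $\gamma_i\in(0,1]$, and either $pe_i=0$ or $p\gamma_i\le1$. The Lang equation $\Fr(w)=w\cdot\xi$ defines an $N\rtimes C$-type with the same tame part as $\rho$.

\begin{lemma}\label{class2}
Put $u=-\sum_{l\ge0}\Fr^l(\xi(x+h)-\xi(x))$. Translation by $h$ twists this type by $-\frac12[\xi,u+\Fr u]$. The degrees occurring here have the form $\gamma_i+p^l(\gamma_j-m)$ with $l\ge0$, $m\ge1$ and $[e_i,\Fr^le_j]\ne0$.
\end{lemma}

\begin{proof}
The conditions on the $\gamma_i$ ensure that $\xi(x+h)-\xi(x)$, and hence $u$, has no terms of positive degree. Replacing $w$ by $w\cdot u$ replaces $\xi$ by
\[u^{-1}\cdot\xi\cdot\Fr u=\xi(x+h)+\tfrac12[\xi,u+\Fr u]-\tfrac12[u,\Fr u].\]
The last term is a trivial class.
\end{proof}

\begin{lemma}\label{centralizer}
Let $V$ be a non-cyclic $I$-invariant $p$-subgroup of $C_G(Q)$ containing $A$. Then $V=A$.
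\end{lemma}

\begin{proof}
By Lemma~\ref{centre}, $A=\Omega_1(Z(V))$. Suppose that $V>A$. Choose $B/A$ irreducible in $Z(V/A)$, with $B$ of exponent $p$ if possible.

If $B$ has exponent $p$, it is non-abelian by Lemma~\ref{centre}. So two distinct weights of $B/A$ in $(0,1]$ have sum $\tau$ or $1+\tau$, and we let $\gamma$ be the smaller. Otherwise the $p$th power map gives $B/A\cong A$, and $\Omega_1(Z_2(V))=A$. As $V$ is not cyclic, $r\ge2$ and $p\tau<1$. In this case let $\gamma=\tau$.

In both cases $2\gamma-1<\tau$, and $A$ has no positive weight below $\tau$. By Lemma~\ref{class2}, the $B$-valued cocycle defined by $\xi=e\langle\pi x^\gamma\rangle$ is translation invariant. Its product with $\rho$ is a deformation with translation series $\varphi$. Modulo $A$ it is $(\rho/A)\otimes\pi x^\gamma$, which is not defined over $k$. This contradicts Lemma~\ref{series}(iii).
\end{proof}

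\section{Involutions in a Sylow normalizer}\label{invol}

\begin{proposition}\label{bigcent}
Suppose that $P\in\Syl_p(G)$ is non-abelian, that $m_p(Z(P))\ge3$, and that $H=N_G(P)$ is strongly $p$-embedded. Then $C_P(t)$ is non-cyclic for every involution $t\in H$.
\end{proposition}

\begin{proof}
Adopt Hypothesis~\ref{hyp1}. By Lemma~\ref{centre}, $A=\Omega_1(Z(P))$, so $r\ge3$. Lemma~\ref{centralizer} shows that $Q\ne A$, so $\tau=1/(q-1)$ by Proposition~\ref{dichotomy}.

Suppose that $C_P(t)$ is cyclic. By Lemma~\ref{singer}, $t$ acts on $A$ as an element of $\GaL_1(q)$, and so it inverts $A$. Let $U$ be given by Lemma~\ref{cyclicfix}. Then $U>A$ as $P$ is non-abelian, and $C_U(Q)=A$ by Lemma~\ref{centralizer}. So $QU/U$ is a non-trivial cyclic group. Its first break $a$ is a multiple of $1/(p-1)$, and a second break would be at least $pa>1$. By Lemma~\ref{series}(i), $QU/U$ has order $p$ and $a\le1$. Put $B/A=C_{U/A}(Q)$. Commutation with an element of $Q\setminus U$ maps $B/A$ bijectively onto $A$, so the weights of $B/A$ are the numbers $p^i\tau-a$ modulo $1$.

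Assume that $a<1$. Then $B/A\not\cong A$, so $B$ is elementary abelian. Put $\gamma=1-a+p\tau$. Apply Lemma~\ref{class2} to $N=B\rtimes(QU/U)$ and
\[ \xi=e\langle Xx^a\rangle+e'\langle\pi x^\gamma\rangle,\]
where $X\in k$ is chosen so that the first term defines $\rho$ modulo $U$. This gives a $B$-valued cocycle for the action through $\rho$. For $l\ge1$ we have
\[ \gamma+p^l(a-1)<0\quad\text{and}\quad a+p^l(\gamma-1)\le p^2\tau-(p-1)a<0.\]
Also $a+\gamma-2<0$. Translation therefore twists the cocycle by a constant multiple of $\pi hx^{p\tau}$. We cancel this by twisting with a multiple of $\pi x^{1+p\tau}$. The product of the resulting cocycle with $\rho$ has translation series $\varphi$, and modulo $A$ it is $(\rho/A)\otimes\pi x^\gamma$. This contradicts Lemma~\ref{series}(iii).

Hence $a=1$. The top group of $\rho/A$ now covers $QU/U$ and is central in $Q/A$, so $Q\cap U\le B$. Choose $z\in C_Q(C)\setminus U$. Then $z^p\in C_B(C)=1$, and $z\notin Z(Q)$ by Lemma~\ref{centre}. So $Q=B\langle z\rangle$. The only exponents at most $1$ of $\langle z\rangle$ and of $B/A$ are $1$ and $\tau$. Thus $\rho$ is the twist, by some $A$-valued class $f$, of the type defined by
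\[ \xi=e\langle Xx\rangle+e'\langle X'x^\tau\rangle,\qquad X,X'\in k^\times.\]
By Lemma~\ref{class2}, the latter type has a translation series whose lowest term is a fixed non-zero multiple of $(1-\tau)XX'h$. Note that $1-\tau\equiv2\pmod p$. The twist $f$ contributes nothing to the coefficient of $h$, because no number $p^j(1+\tau)$ with $j\ge0$ is an exponent. Hence $n\le0$. Replacing $(X,X')$ by $((1+\pi)X,(1+\pi)^{-1}X')$ preserves the lowest term of $\varphi$. This again contradicts Lemma~\ref{series}(iii).
\end{proof}

\section{Elementary abelian Sylow $p$-subgroups}\label{abelian}

\begin{hypothesis}\label{hyp2}
$P\in\Syl_p(G)$ is elementary abelian of order $q=p^r$ with $r\ge3$, the subgroup $H=N_G(P)$ is strongly $p$-embedded, and $H/P$ acts faithfully on $P$ as a subgroup of $\GaL_1(q)$.
\end{hypothesis}

The aim of this section is the following theorem.

\begin{theorem}\label{L2}
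Under Hypothesis~\ref{hyp2}, $G$ has a normal subgroup isomorphic to $\PSL_2(q)$.
\end{theorem}

Put $\theta=1/(q-1)$, and let $H_0$ be the preimage of $\F_q^\times$ in $H$. Choose $\F_q^\times$-eigenvectors $e_j\in P\otimes k$, $j\in\mathbb Z/r$, with $\Fr(e_j)=e_{j+1}$. Call an essential cover \emph{standard} if its slope is $1+d\theta$ for an integer $d$ with $2\le d\le p$. (We no longer use the notation $d$ and $n$ of Section~\ref{inertia}.)

\begin{lemma}\label{standard}
\begin{enumerate}
\item If $H\le M<G$, the covers which are minimal with respect to $M$ are standard.
\item A standard cover has inertia group in a conjugate of $H_0$. After an affine substitution and a Frobenius pull-back, its type is given by $e_0x^{1+d\theta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subgroup $M$ is strongly $p$-embedded, and we apply Lemma~\ref{centre} with $Z=P$. As $P$ is elementary abelian, the slope is an exponent, so it is the second smallest one. This is $1+\tau$, unless $\tau=\theta$, when it is $1+p\theta$.

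In (ii), the Frobenius orbit of $d\theta$ modulo $1$ has length $r$. So the top group is $P$, and $|C|=(q-1)/(d,q-1)$. By Lemma~\ref{singer}(i), $C$ contains an element of order $\ell$. The centralizer of this element in $\GaL_1(q)$ is $\F_q^\times$. There is just one exponent below the slope, and its term is removed by a translation. Frobenius pull-back shifts the index $j$.
\end{proof}

Let $\mathcal D$ be the set of $d$ which occur for standard covers, and put $d_0=\min\mathcal D$. A \emph{datum} consists of $m\ge2$ distinct points $x_b$ of an algebraically closed field, with numbers $d_b\in\mathcal D$, such that $\prod(x-x_b)^{-d_b}$ is the derivative of a rational function $v$. We choose $v$ to vanish at infinity and to have poles only at the $x_b$, of orders $d_b-1$. The \emph{size} of the datum is $D'=\sum d_b$. Its function
\[ f=v\prod(x-x_b)^{qd_b\theta}\quad\text{satisfies}\quad f'=\prod(x-x_b)^{d_b\theta}.\]
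It has order $1+d_b\theta$ at $x_b$. Its degree is $n'+D'\theta$, where $n'=D'-\operatorname{ord}_\infty v\ge m$. Since $f'$ has degree $D'\theta$, the degree of $f$ is divisible by $p$. Equivalently, $p$ divides $\operatorname{ord}_\infty v$, and so $D'\ge p+2$. Call the datum \emph{small} if $n'\le p$.

\begin{lemma}\label{glue}
A small datum of size $D'$ gives a non-standard essential cover of slope $1+D'\theta$.
\end{lemma}

\begin{proof}
Give the field of the datum the trivial absolute value, and take $\lambda$ in a valued extension with $|\lambda|>1$. The class $e_0\lambda f$, over the Kummer cover on which $f$ is defined, gives an $H_0$-torsor. On $|x-x_b|<1$ we have $\lambda f=X^{1+d_b\theta}$, where $X$ is a coordinate identifying this disc with a disc of radius greater than $1$. By Lemma~\ref{standard}(ii) and (P2), we can glue in a standard cover in the coordinate $X$. The resulting cover is essential. At infinity, the terms of $f$ of positive degree have degrees $n'+D'\theta$, $1+D'\theta$ and possibly $D'\theta$. The first is equivalent to a term of degree $(n'+D'\theta)/p<1+D'\theta$.
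\end{proof}

Let $\sigma_1$ be the least slope of a non-standard essential cover.

\begin{lemma}\label{sigma1}
The essential covers of slope $\sigma_1$ have inertia groups in conjugates of $H_0$. We have $\sigma_1=1+D\theta$, where $D$ is an integer with
\[p<D<p^2,\qquad D\not\equiv1\pmod p,\qquad D\le pd_0.\]
The last inequality is strict unless $\mathcal D=\{2\}$.
\end{lemma}

\begin{proof}
Differentiation shows that, up to constant factors, the following functions $v$ come from small data.
\begin{enumerate}
\item If $d_0=2$, take $v=(x^p-x)^{-1}$. The size is $2p$, and $n'=p$.
\item If $d_0\ge3$, take $v=x(x^m-1)^{1-d_0}$, where $2\le m<p$ and $m(d_0-1)\equiv1\pmod p$. The size is $md_0$, and $n'=m+1$.
\item If $d_0=2<d\in\mathcal D$, take $v=x^{1-d}(x^{p+1-d}-1)^{-1}$. The size is $2p+2-d$, and $n'=p+2-d$.
\end{enumerate}
By Lemma~\ref{glue}, $\sigma_1$ exists and satisfies the stated upper bounds.

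Consider the class of essential covers of slope $\sigma_1$ whose inertia group lies in no conjugate of $H_0$. For a member over a valued field, Lemma~\ref{Hstructure} gives an $H/H_0$-torsor off the tails. It is tame and ramified at infinity, so it is ramified around some tail. That tail is not standard, so it has slope $\sigma_1$. Thus the class is stable. It is also preserved by the deformations used in Lemma~\ref{centre}. If it were non-empty, the proofs of Lemmas~\ref{centre} and \ref{standard}(i) would show that its members are standard. So it is empty.

Hence $D$ is an integer. As $\sigma_1$ is an exponent, $D\not\equiv1\pmod p$. As the cover is not standard, $D>p$.
\end{proof}

Choose $n\equiv D\pmod p$ with $2\le n\le p$, and put $\gamma=(n+D\theta)/p$. Then $\gamma$ is prime to $p$, and
\[\sigma_1/p<\gamma<\sigma_1<1+1/p.\]
After scaling $x$ and renumbering the $e_j$, an essential cover $Y$ of slope $\sigma_1$ has type
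\begin{equation}\label{type}
e_0x^{\sigma_1}+\mu e_{-1}x^\gamma+\nu e_0x^{D\theta}.
\end{equation}
Indeed, as $D$ has two digits and $r\ge3$, these terms account for all exponents up to $\sigma_1$. Translations change only $\nu$.

Suppose that such a cover $Y$ is defined over a valued field. Its tails have centres $x_b$ and slopes $1+d_b\theta$ with $d_0\le d_b\le D$. Off the tails, $Y$ is induced from an $H_0$-torsor. Modulo $P$, this is a Kummer cover branched at the $x_b$ and infinity. The $P$-torsor over it is given locally by a class $\sum e_jf_j$, where $f_j$ is an analytic function times a product of powers of the $x-x_b$ with exponents in $\theta\mathbb Z$.

Let $T$ be the tree of discs which contain a tail. Its leaves are the tails, and its top edge leads to infinity. A disc in $T$ has one upward direction, and one downward direction for each residue disc. On an annulus in any direction off the tails, the class has a \emph{reduced} Laurent expansion, in which all exponents are prime to $p$. This is unique up to terms of norm at most $1$. Let $\delta_j$ be $\log^+$ of the norm of its $j$th component, and put $\delta=\max\delta_j$. On each edge these are convex piecewise linear functions of the logarithm of the radius. We call their derivatives \emph{rates}. In a residue disc containing no tail, the exponents are positive integers, so a positive $\delta_j$ has rate at least $1$.

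\begin{lemma}\label{vertex}
Suppose that $\delta>0$ at a disc $\xi\in T$ in some direction. Then $\delta$ has the same value at $\xi$ in all directions. If $\delta_j>\delta/p$ at $\xi$ in some direction, then $\delta_j$ has the same value in all directions, and its rates satisfy
\[ \text{upward rate}-1=\sum(\text{downward rate}-1).\]
\end{lemma}

\begin{proof}
Take $\xi$ to be the unit disc. Near its Gauss point, we may take each $f_j$ to be a rational function times its Kummer factor. Decompose $f_j$ with respect to the $p$-basis $1,x,\dots,x^{p-1}$, which is orthogonal for the Gauss norm. Remove the $p$th power part and add its $p$th root to $f_{j-1}$. Repeating this, we arrange that for each $j$ either $\|f_j'\|=\|f_j\|$, or $\|f_j\|$ is less than any prescribed number greater than $1$.

In any direction, let $a_{j,\alpha}$ be the Laurent coefficients of $f_j$. The reduced coefficients are
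\begin{equation}\label{reduced}
a_{j,\alpha}+a_{j+1,p\alpha}^{1/p}+a_{j+2,p^2\alpha}^{1/p^2}+\cdots\qquad(p\nmid\alpha).
\end{equation}
Hence $\delta=\max\log\|f_j\|$. Also $\delta_j=\log\|f_j\|$ as soon as either side exceeds $\delta/p$. In that case, scale $f_j'$ to norm $1$ and reduce it. A downward rate minus $1$ is the order of this reduction at the corresponding point, and the upward rate minus $1$ is its degree.
\end{proof}

At the boundary of a tail, $\delta$ is zero and has rate $1+d_b\theta$. By convexity and Lemma~\ref{vertex}, $\delta$ is positive elsewhere on $T$, and on each edge
\begin{equation}\label{budget}
1+\theta\sum_{b\text{ below the edge}}d_b\ \le\ \text{rate of }\delta\ \le\ \sigma_1.
\end{equation}

\begin{proposition}\label{onetail}
If $|\mu|>1$ in \eqref{type}, then $D=pd_0$, and $Y$ has exactly one tail. This tail has slope $1+d_0\theta$.
\end{proposition}

\begin{proof}
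Near infinity $\delta_0=\delta$. Suppose that this fails somewhere on $T$, and descend to a point $\xi$ where it first fails, in some direction. In that direction $\delta_0$ has rate $1+D_1\theta$, with $D_1\le D$ by Lemma~\ref{vertex}. There $\delta=\delta_j$ for some $j$, with a rate $1+D_2\theta$ such that $d_0\le D_2<D_1$. Comparing Kummer factors gives $D_2\equiv p^jD_1\pmod{q-1}$. Since $D_1<p^2$ and $r\ge3$, a rotation of digits can decrease $D_1$ only by dividing it by $p$. Thus $D\ge D_1=pD_2\ge pd_0\ge D$. Equality holds throughout. By \eqref{budget} there is one tail in this direction, with $d_b=d_0$, and by Lemma~\ref{vertex} there is no other. This is the assertion.

So we assume that $\delta_0=\delta$ on $T$ and seek a contradiction. The leading term of every tail now involves $e_0$. So the rate of $\delta$ is congruent modulo $1$ to the left side of \eqref{budget}, and hence equals it. Thus $\delta$ is linear on each edge, and $D=\sum d_b$. On the top edge, at radius $s$,
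\begin{equation}\label{top}
\delta=\sigma_1\log s,\qquad\delta_{-1}\ge\log|\mu|+\gamma\log s.
\end{equation}
If there were only one tail, this edge would end at $s=1$, and $\delta_{-1}$ would exceed $\delta$ there. So there are at least two tails, and they are all standard.

Put $\varepsilon_b=p^{r-1}d_b\theta$. On the edge above the tail $b$, the exponents of $f_{-1}$ are congruent to $\varepsilon_b$ modulo $1$. Now $p$ divides $\varepsilon_b$, and $1/p<\varepsilon_b<1+1/p$. Hence
\begin{equation}\label{gap}
\alpha\equiv\varepsilon_b\ (\mathrm{mod}\ 1),\quad p\nmid\alpha,\quad\alpha>1/p\qquad\Longrightarrow\qquad\alpha\ge1+\varepsilon_b.
\end{equation}
Close to the tail, Lemma~\ref{standard}(ii) gives $\delta_{-1}<\delta/p$.

Call an edge \emph{steep} if on its interior $\delta_{-1}$ exceeds $\delta/p$ and has rate at least $1+1/p$. The top edge is not steep, by \eqref{type}. Suppose that $\delta_{-1}>\delta/p$ at a branch point, and that each downward edge there is steep or ends at a tail. Convexity, \eqref{gap} and Lemma~\ref{vertex} show that the upward edge is then steep. By induction up the tree, there is therefore a branch point $\xi$ whose downward edges all end at tails and whose upward edge is not steep. We have $\delta_{-1}\le\delta/p$ at $\xi$ and so, by convexity, on its downward edges.

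Take $\xi$ to be the unit disc, and choose the $f_j$ as in the proof of Lemma~\ref{vertex}. Let $F$ be the reduction of $f_0+f_{-1}^p$, scaled to norm $1$. The rates of $\delta_0$ show that we may take $F'=\prod(x-\bar x_b)^{d_b\theta}$, the product being over the tails below $\xi$. These tails thus form a datum, of size $D'\le D$. If $f$ is its function, then $F=f+w^p$ for some $w$. By \eqref{reduced}, in any direction, the reduced terms of exponent $\alpha$ in component $-1$ which attain $\delta/p$ at $\xi$ correspond to the terms of $F$ of exponent $p\alpha$.

At $\bar x_b$, every such $\alpha$ is at least $(1+d_b\theta)/p$, because $\delta_{-1}\le\delta/p$ on the edge. Also $f$ has order $1+d_b\theta$ there. By \eqref{gap}, $w'$ has order at least $\varepsilon_b$ at $\bar x_b$. It has no pole at any other finite point, since the reduced exponents there are positive. So, if $w'\ne0$, it has degree at least $p^{r-1}D'\theta$. As $\deg f<qD'\theta$, the upward rate of $\delta_{-1}$ is then at least $1+p^{r-1}D'\theta$, and the upward edge is steep. Hence $w'=0$.

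The upward rate is now $(n'+D'\theta)/p=p^{r-1}D'\theta-(\operatorname{ord}_\infty v)/p$; this number is prime to $p$ because $0<\operatorname{ord}_\infty v<p^2$. As the edge is not steep, $n'\le p$, so the datum is small. Lemma~\ref{glue} and the choice of $\sigma_1$ give $D'=D$. Thus $\xi$ is the lower end of the top edge. In the original coordinate it has radius $s>1$, and \eqref{top} gives $\log|\mu|\le(\sigma_1/p-\gamma)\log s<0$. This is the required contradiction.
\end{proof}

\begin{corollary}\label{dtwo}
$\mathcal D=\{2\}$ and $\sigma_1=1+2p\theta$.
\end{corollary}

\begin{proof}
By (P1), there is an essential cover of type \eqref{type} with $\mu$ transcendental over $k$. A finitely generated field of definition has an absolute value with $|\mu|>1$. Apply Proposition~\ref{onetail} and Lemma~\ref{sigma1}.
\end{proof}

Put $\sigma=1+2\theta$, and let $\rho$ be the type $e_0x^\sigma$. Its inertia group $I$ is normal in $H$, has order $q(q-1)/2$ and satisfies $C_G(I)=1$.

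\begin{proposition}\label{unique}
Up to isomorphism, there is exactly one cover of type $\rho$.
\end{proposition}

\begin{proof}
Let $\mathcal T$ be the set of such covers over $k$. It is non-empty. Its members are essential, since a monodromy group contained in $H$ is a $p$-group. They are therefore minimal. Covers with this ramification filtration have bounded genus, so they are parametrized by a $k$-scheme of finite type. By Lemma~\ref{standard} and Proposition~\ref{rigid}, each geometric fibre is defined over k up to an affine substitution. Noetherian induction shows that there are finitely many of them up to such substitutions. Only finitely many affine substitutions preserve $\rho$, and these are defined over $k$. So $\mathcal T$ is finite, and it does not grow when $k$ is extended.

Let $c$ be transcendental and put $g(x)=x^p-cx$. We count the covers of type $\rho(g(x))$ using two absolute values.

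First take $|c|>1$. The preimage of the unit disc under $g$ consists of $p$ discs, and $g$ is injective on a slightly larger disc around each. On each of these we may take $Y_b(g(x))$ for an arbitrary $Y_b\in\mathcal T$. By (P2) we obtain $|\mathcal T|^p$ essential covers of type $\rho(g(x))$. Their reductions show that they are pairwise non-isomorphic.

These covers are defined over a finitely generated field, on which we now choose an absolute value with $|c|<1$. Let $Y$ be one of them. In the coordinate $X=x-a$, its type is
\[ e_{-1}X^\sigma-\sigma c\,e_0X^{\sigma_1}+\sigma g(a)^{1/p}e_{-1}X^{2\theta}.\]
After scaling, this has the form \eqref{type} with $|\mu|>1$. So $Y$ has a single tail $D(a,s)$, and this has slope $\sigma$. Outside the tail, the reduced expansion of the class consists of the displayed terms and terms of negative degree. As $\delta$ tends to zero at the tail, the latter have norm at most $1$ and can be dropped. Since the rate of $\delta$ at the tail is $\sigma$, we get $s=1$ and $|g(a)|\le1$. Thus the tail is the unit disc, and on $|x|>1$ the cover $Y$ is given by $\rho(g(x))$.

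The reduction of $Y$ has type $\rho(x^p)$, so it is $Y_0(x^p)$ for some $Y_0\in\mathcal T$. Now $Y$ and $Y_0(g(x))$ are isomorphic on the unit disc, hence on a slightly larger disc, and also on $|x|>1$. The two isomorphisms agree on the overlap because $C_G(I)=1$. So $Y\cong Y_0(g(x))$. It follows that $|\mathcal T|^p\le|\mathcal T|$, and so $|\mathcal T|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{L2}]
Let $Y$ be the cover of type $\rho$, and let $L\ge I$ be its monodromy group. Put $u=x^{(q+1)/2}$. Then $\rho$ is the pull-back of $e_0u^{2\theta}$. By Proposition~\ref{unique}, $Y(\zeta x)\cong Y$ whenever $\zeta^{(q+1)/2}=1$. These isomorphisms are unique, so $Y$ descends to a branched cover of the $u$-line. At infinity it has inertia group $I$ and lower break $1$. At $0$ it has ramification index dividing $(q+1)/2$, and it is unramified elsewhere. For a component with group $L_1\ge L$ and genus $g$, we obtain
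\[ 2g-2\le|L_1|\Bigl(\frac{q-2}{|I|}-\frac2{q+1}\Bigr)=-\frac{4|L_1|}{q(q^2-1)}.\]
Thus $g=0$ and $|L_1|\le q(q^2-1)/2$. As $P$ is not normal in $L_1$, Dickson's list of the finite subgroups of $\mathrm{PGL}_2(k)$ \cite[II.8.27]{Hu} gives $L=L_1\cong\PSL_2(q)$.

Conjugation by an element of $H$ changes $\rho$ only by a scaling and a Frobenius pull-back. Neither changes the monodromy group, so $H$ normalizes $L$ by Proposition~\ref{unique}. Suppose that $M=N_G(L)<G$. By Lemma~\ref{standard} and Corollary~\ref{dtwo}, a cover which is minimal with respect to $M$ is standard of slope $\sigma$. Its monodromy group is then conjugate to $L\le M$, which is absurd. So $L$ is normal in $G$.
\end{proof}

\section{Proofs of the Main Theorems}\label{last}

\begin{proof}[Proof of Theorem~\ref{T1}]
Put $V=O_p(H)$. Then $C_H(V)\le V$, and $V$ is not cyclic since $m_p(H)\ge3$. Adopt Hypothesis~\ref{hyp1} with $Q\le P$. Lemma~\ref{centre}, applied to $A\,\Omega_1(C_{Z(V)}(Q))$, gives $\Omega_1(Z(P))\le A\le Z(V)$. If $[V,Q]\ne1$, then $P$ is non-abelian and $Q\ne A$. So (ii) holds by Proposition~\ref{dichotomy}.

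Assume that $[V,Q]=1$. Then $V=A$ by Lemma~\ref{centralizer}, so $H/A\le\GL_r(p)$, and $m_p(H)\ge3$ forces $r\ge3$. By Lemmas~\ref{centre} and \ref{singer}, $H/A\le\GaL_1(q)$. By the elementary results \cite[3.2--3.4]{PS}, $S=F^*(G)$ is a non-abelian simple group and $H\cap S$ is strongly $p$-embedded in $S$. As $A$ is the unique minimal normal subgroup of $H$, we have $A\le S$. Since $H\cap S$ controls $p$-fusion in $S$, it has no quotient of order $p$. But $\GaL_1(q)$ has a normal $p$-complement, so $A\in\Syl_p(S)$. Thus $S$ satisfies Hypothesis~\ref{hyp2}, and Theorem~\ref{L2} gives (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
By the Odd Order Theorem \cite{FT2}, $H$ is soluble. No non-trivial element of $H$ is conjugate in $H$ to its inverse, so Theorem~\ref{T1}(i) holds. As $H$ contains a Borel subgroup of $F^*(G)$, the number $(p^r-1)/2$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
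The subgroup $H$ is strongly $p$-embedded and $p$-soluble, and $F^*(H)=P$. Suppose that $G\not\cong\PSL_2(p^r)$. By Theorem~\ref{T1}, $P$ is non-abelian and $|H|$ is even. Proposition~\ref{bigcent} completes the proof of (i), and (ii) then follows from Theorem~\ref{PSthm}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C4}]
Use Theorem~\ref{T2} if $|H|$ is odd, and Theorem~\ref{PSthm} if it is even.
\end{proof}

\end{document}
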